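\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\uin}{u_{\mathrm{in}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}

\title{A limsup zeroth law of turbulence for all Leray--Hopf solutions}
\author{Claude}
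\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the flat three-torus, and on every smooth bounded domain in $\RR^3$, we construct one body force with bounded derivatives of all orders that produces anomalous dissipation in the Navier--Stokes equations for every small viscosity and every Leray--Hopf solution. On a sequence of time intervals of diverging length, the mean energy and the mean dissipation rate are bounded above and below by constants independent of the viscosity and of the solution. For a Baire generic viscosity and initial datum, some Leray--Hopf solution obeys the same bounds on intervals $[0,T_j]$ with $T_j\to\infty$. We call this a limsup zeroth law. The proof combines the scheduling argument of Sorella and Villringer for the limsup fast dynamo with a nonlinear wave at the viscous scale, fed by a rotating strain. We do not prove the law for a steady force or for ordinary limits of time averages.
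\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a fluid is stirred at a fixed large scale, the power needed to keep it moving appears not to depend on the viscosity, provided the viscosity is small. This observation is the starting hypothesis of Kolmogorov's theory and is known as the zeroth law of turbulence \cite{Frisch}. In an experiment the stirring mechanism stays the same while the viscosity is lowered, and nobody prepares the initial state. A mathematical version of the law should therefore concern one smooth force, all small viscosities and all solutions.

Let $\Omega$ be the flat torus $\TT^3$ or a smooth bounded domain in $\RR^3$. We consider
\begin{equation}\label{NS}\tag{NS}
\partial_t u+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \nabla\cdot u=0,\qquad u(0)=\uin\in H .
\end{equation}
On the torus, velocities and forces have zero mean. On a domain we impose $u=0$ on $\partial\Omega$. We write $H$ for the corresponding space of solenoidal $L^2$ fields and $\|\cdot\|$ for the $L^2$ norm. For a bounded time interval $I$, the mean square velocity and the mean dissipation rate are
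\[
U_I^2=\frac1{|I|}\int_I\|u\|^2\dd t,\qquad \epsilon_I=\frac{\nu}{|I|}\int_I\|\nabla u\|^2\dd t .
\]
Given $\Gamma>1$, we say that $u$ is \emph{$\Gamma$-anomalous on $I$} if
\begin{equation}\label{eq:Z}
\Gamma^{-1}\le U_I^2\le\Gamma\qquad\text{and}\qquad\Gamma^{-1}\le\epsilon_I\le\Gamma .
\end{equation}
In that case the Reynolds number is of order $1/\nu$, while $\epsilon_I/U_I^3\ge\Gamma^{-5/2}$. Two forms of the law can now be distinguished. In both, $f$ and $\Gamma$ must be independent of $\nu$.
\[
\begin{aligned}
&\textbf{Zeroth law:}&&\text{\eqref{eq:Z} holds on $[0,T]$ for all large $T$.}\\[3pt]
&\textbf{limsup zeroth law:}&&\text{\eqref{eq:Z} holds on a sequence of intervals of diverging length.}
\end{aligned}
\]
We prove the second form for all solutions. For generic parameters and suitable solutions, we show that the intervals can be taken to start at time zero. Let $C_b^\infty$ denote the smooth functions whose space-time derivatives of every order are bounded.

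\begin{theorem}\label{thm:main}
There exist $\nu_0>0$, $\Gamma>1$ and a force $f\in C_b^\infty([0,\infty)\times\overline\Omega;\RR^3)$ with the following properties.
\begin{enumerate}
\item[(i)] For every $\nu\in(0,\nu_0]$ there are intervals $I_n$, $n\ge\nu_0/\nu$, with $|I_n|\ge n$, such that every Leray--Hopf solution of \eqref{NS} with viscosity $\nu$ is $\Gamma$-anomalous on $I_n$ as soon as $n\ge\|\uin\|$.
\item[(ii)] There is a residual set of pairs $(\nu,\uin)\in(0,\nu_0]\times H$ for which some Leray--Hopf solution of \eqref{NS} is $\Gamma$-anomalous on $[0,T_j]$ for a sequence $T_j\to\infty$. In particular,
\[
\limsup_{T\to\infty}\frac{\epsilon_{[0,T]}}{U_{[0,T]}^3}\ge\Gamma^{-5/2}.
\]
The force can be chosen so that this set contains any countable set given in advance, for instance all pairs $(\nu,0)$ with $\nu$ rational.
\end{enumerate}
\end{theorem}

The intervals in (i) do not depend on the solution. Hence \eqref{eq:Z} also holds, for large $n$, after averaging over any ensemble of solutions with bounded initial data.

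The theorem has clear limits. The intervals depend on $\nu$, and we have no $\nu$-independent bound on the energy between them. The force is not steady, and it has long pauses during which the flow comes almost to rest. The dissipation takes place at the scale $\sqrt\nu$, and we make no claim about an inertial range.

\subsection{Literature and main challenges of the zeroth law}

Doering and Foias \cite{DF} proved that, for long time averages, $\epsilon/U^3$ is bounded above at large Reynolds number by a constant depending on the shape of the force. Lower bounds are harder, because laminar flows have $\epsilon/U^3\to0$. See \cite{CTV} for a discussion of the problem and \cite{Drivas} for a recent survey.

Bru\`e and De Lellis \cite{BDL} obtained anomalous dissipation on a finite time interval, along a sequence of viscosities, with $\nu$-dependent forces bounded in $C_tC_x^\alpha$ for all $\alpha<1$. They asked whether the force can be made independent of $\nu$ \cite[Question 2.1]{BDL}. Their construction has been developed in several directions \cite{BCCDS,JS,CP,Li}, with forces that depend on $\nu$ and lose regularity in the limit.

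The closest earlier result is due to Cheskidov \cite[Theorem 1.3]{Ch}. He constructs time-periodic solutions, for a sequence $\nu_j\to0$, that saturate the Doering--Foias bound, with forces $f^{\nu_j}$ converging in $C(\RR;L^2)$. He points out that these particular solutions may be unstable, and he poses the problem of an anomaly that survives ensemble averaging. His averages are true limits, which ours are not. On the other hand, Theorem \ref{thm:main} uses a single smooth force and covers all small viscosities and all solutions. It answers the limsup, long time versions of the questions in \cite{BDL} and \cite{Ch}. We know of no earlier result of this kind for all Leray--Hopf solutions with a deterministic force.

The main idea comes from dynamo theory. Rowan \cite{Rowan} treated a sequence of diffusivities with one velocity field by returning to each of them infinitely often. Sorella and Villringer \cite{SV} reached all small diffusivities. They showed that the growth produced by a building block persists under perturbation, covered the diffusivities by compactness, and let the field relax before each new visit. The fast dynamo conjecture itself has since been proved by other methods \cite{CZSV}.

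There are two obstacles to using this scheme for \eqref{NS}. First, the building blocks must be bounded in every $C^k$ uniformly in $\nu$, or their concatenation will not lie in $C_b^\infty$. The forces in the works above do not have this property. Second, the equation is nonlinear. A force tuned to one viscosity may drive solutions with other viscosities through singularities, after which uniqueness is unknown.

\subsection{Strategy of the proof}

The building block is a \emph{cycle}: a smooth solution that starts and ends at rest and lasts for a time $T=(\log\nu)^2$. To leading order it is
\[
V(t,x)+b\,\cos(x_3/\sqrt\nu)\,e_1(t),
\]
where $V$ is a smooth planar flow, linear on the support of the slowly varying amplitude $b$, and $e_1$ is a rotating horizontal unit vector. The strain of $V$ competes with viscous damping at a rate of order one. We let the wave grow from a size smaller than any power of $\nu$, hold it at size one for a time $T/3$, and let it decay. The self-interaction of the wave does not oscillate at leading order, so a smooth force can balance it. We then remove the oscillating errors to all orders in $\sqrt\nu$. This requires a linear estimate whose constants grow only polynomially in $T$ (Lemma \ref{lem:chain}).

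Several ingredients of the cycle have precedents. Waves on linear flows are classical \cite{CC,LH}, and short waves that modify the mean flow at leading order appear in the formal asymptotics of \cite{HL,BB}. Amplifying tiny high-frequency seeds in order to keep the force regular is a feature of the blow-up constructions of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} and of OpenAI \cite{OAI,LR}. Our linear estimate uses Arnold's energy--enstrophy functional \cite{AK} and compensating terms in the style of Shizuta and Kawashima \cite{SK}. No theorem from these works is used.

The force is assembled from two kinds of stages:
\[
\begin{array}{ll}
\text{odd stages:}&\boxed{\text{long pause}}\ \boxed{\text{$n$ cycles}}\\[6pt]
\text{even stages:}&\boxed{\text{long pause}}\ \boxed{\text{one chosen solution is stopped}}\ \boxed{\text{very many cycles}}
\end{array}
\]
The odd stages follow \cite{SV}. After the pause all solutions are close to rest, so they follow the cycles if their viscosity is close enough to the tuned one. The tolerance shrinks with $n$, so we cover the viscosities afresh for each $n$. This gives (i). For (ii) the cycles must last longer than the whole past, pause included, and relaxation alone is too slow. We therefore bring one solution exactly to rest in unit time. A Borel selection of solutions and a category argument extend the conclusion to generic parameters.

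\section{Preliminaries on Leray--Hopf solutions}\label{sec:LH}

This section collects standard facts; see \cite{RRS} for background. The lemmas are proved in Appendix \ref{sec:app}. Forces are smooth throughout. We write $H^1_\sigma$ for the solenoidal $H^1$ fields that satisfy the boundary or mean condition, and $\mu>0$ for the constant in $\mu\|u\|^2\le\|\nabla u\|^2$ on $H^1_\sigma$.

\begin{definition}
A \emph{Leray--Hopf solution} starting at time $t_0$ is a weak solution $u\in L^2_{\rm loc}H^1_\sigma$, weakly continuous in $H$, such that
\begin{equation}\label{eq:EI}
\|u(t)\|^2+2\nu\int_{t'}^t\|\nabla u\|^2\le\|u(t')\|^2+2\int_{t'}^t(f,u)\qquad\text{for all }t\ge t'
\end{equation}
holds for $t'=t_0$ and for almost every $t'>t_0$. A time $t'$ for which \eqref{eq:EI} holds is \emph{admissible}.
\end{definition}

Such solutions exist for all data in $H$. A concatenation of Leray--Hopf solutions on consecutive intervals is again one, and the junction times are admissible.

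\begin{lemma}\label{lem:energy}
Let $u$ be a Leray--Hopf solution starting at time $0$, and let $R\ge\|\uin\|+\int_0^{t_1}\|f\|\dd t$. Then
\[
\|u(t)\|^2+2\nu\int_0^t\|\nabla u\|^2\le R^2\qquad\text{for }t\le t_1 .
\]
If $f=0$ on $[t_1,t_1+Q+1]$, then $\|u(t)\|^2\le R^2/(\mu\nu Q)$ for $t\in[t_1+Q,t_1+Q+1]$.
\end{lemma}

\begin{lemma}\label{lem:stab}
Let $\bar u$ be a smooth solution on $[t_0,t_1]\times\overline\Omega$ with viscosity $\bar\nu$ and force $\bar f$, and suppose that it is $\Gamma_0$-anomalous on $I=[t_*,t_1]\subset[t_0,t_1]$. There is $\omega>0$ with the following property. Let $u$ be a Leray--Hopf solution with viscosity $\nu$, whose force equals $\bar f$ on $[t_0,t_1]$. If $|\nu-\bar\nu|<\omega$ and $\|u(t')-\bar u(t')\|<\omega$ at some admissible time $t'\in[t_0,t_*]$, then $u$ is $2\Gamma_0$-anomalous on $I$.
\end{lemma}

\begin{lemma}\label{lem:borel}
Fix a force on $[t_0,\infty)$. To each $(\nu,w)\in(0,\infty)\times H$ one can assign a Leray--Hopf solution $u$ with viscosity $\nu$ and $u(t_0)=w$, so that $(\nu,w)\mapsto u(t)\in H$ is Borel for every $t$.
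\end{lemma}

We also use the classical eventual regularity and decay of unforced solutions \cite{Heywood,FS,RRS}.

\begin{theorem}\label{thm:eventual}
A Leray--Hopf solution with $f=0$ is smooth on $[t_*,\infty)\times\overline\Omega$ for some $t_*$, and $\|u\|_{C^k([t,t+1]\times\overline\Omega)}\to0$ as $t\to\infty$, for every $k$.
\end{theorem}

\section{Preliminaries on waves in a rotating strain}\label{sec:waves}

After a translation, $\Omega$ contains a closed Euclidean ball $\overline{B_{4r}}$ centred at the origin. Fix $0\ne a_0\in C_c^\infty(B_r)$ and put $a=a_0^2$. Fix also a smooth $\varrho:[0,1]\to[0,\infty)$ with
\[
|\varrho'|\le\tfrac12,\qquad\varrho=0\ \text{ on }[\tfrac13,\tfrac23],\qquad\varrho\ge\tfrac1{20}\ \text{ on }[0,\tfrac1{10}]\cup[\tfrac9{10},1].
\]
For a parameter $T\ge10$ and $t\in[0,T]$, set
\[
\eta(t)=e^{-T\varrho(t/T)},\qquad s(t)=1-\varrho'(t/T)\in[\tfrac12,\tfrac32],\qquad\tau(t)=\int_0^ts .
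\]
Then $0<\eta\le1$ and $\dot\eta=(s-1)\eta$. All derivatives of $s$ are bounded, and $|\partial_t^k\eta|\le C_k\eta$. Here and in the rest of this section, constants do not depend on $T$ unless we say so.

\subsection{The background flow}
Write $x=(x_h,x_3)$, let $\hat e_i$ be the standard basis, and put
\[
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad A_0=\begin{pmatrix}-1&1\\-1&1\end{pmatrix},\qquad K=A_0-J=\begin{pmatrix}-1&2\\-2&1\end{pmatrix},
\]
\[
A(t)=s\,e^{\tau J}A_0e^{-\tau J},\qquad\Phi(t)=e^{\tau J}e^{\tau K},\qquad e_i(t)=e^{\tau J}\hat e_i\quad(i=1,2).
\]
A direct computation gives
\begin{equation}\label{eq:frame}
\dot\Phi=A\Phi,\qquad\det\Phi=1,\qquad\dot e_1+Ae_1=-se_1,\qquad\dot e_2+Ae_2=se_2 .
\end{equation}
Since $K^2=-3\,\mathrm{Id}$ and $|K|=3$, we have $|\Phi^{\pm1}|\le2$, and all time derivatives of $\Phi^{\pm1}$ are bounded. Thus the flow of $A$ remains bounded, although by \eqref{eq:frame} it amplifies a velocity perturbation directed along $e_1$.

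The matrix $A$ is traceless, so $(Ax_h,0)=\nabla\times(\Psi\hat e_3)$ for a quadratic form $\Psi(t,x_h)$. Take $\chi_0\in C_c^\infty(B_{4r})$ equal to $1$ on $B_{3r}$, and define
\[
V=\nabla\times(\chi_0\Psi\hat e_3).
\]
This field is solenoidal, it equals $(Ax_h,0)$ on $B_{3r}$, and all its derivatives are bounded.

\subsection{Profiles}
Let $\delta=\sqrt\nu$. A \emph{profile} is a smooth function $g(t,X,\zeta)$ on $[0,T]\times\RR^3\times(\RR/2\pi\mathbb Z)$ that vanishes for $|X|\ge r$. We write $\langle g\rangle$ for its mean in $\zeta$ and $\Pi g=g-\langle g\rangle$. On profiles with zero mean, $\partial_\zeta^{-1}$ is the antiderivative with zero mean. A profile defines a function supported in $\overline{B_{2r}}$ by
\[
g^\sharp(t,x)=g\big(t,(\Phi(t)^{-1}x_h,x_3),x_3/\delta\big).
\]
Introduce the operators
\[
D_i=(e^{-\tau K}\hat e_i)\cdot\nabla_{X_h},\qquad D=(D_1,D_2),\qquad\partial_*=\partial_\zeta+\delta\partial_{X_3},\qquad\Delta_*=\partial_*^2+\delta^2(D_1^2+D_2^2).
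\]
The chain rule gives
\begin{equation}\label{eq:chainrule}
(\partial_t+V\cdot\nabla)g^\sharp=(\partial_tg)^\sharp,\quad e_i\cdot\nabla g^\sharp=(D_ig)^\sharp,\quad\delta\partial_{x_3}g^\sharp=(\partial_*g)^\sharp,\quad\nu\Delta g^\sharp=(\Delta_*g)^\sharp .
\end{equation}

Given profiles $\psi=(\psi^1,\psi^2)$ and $q$ with zero mean, put
\begin{equation}\label{eq:w}
v=\partial_*\psi,\qquad W=-D\cdot\psi,\qquad w=(v^1)^\sharp e_1+(v^2)^\sharp e_2+\delta W^\sharp\hat e_3 .
\end{equation}
With $\cN=v\cdot D+W\partial_*$ and $\Sigma=\mathrm{diag}(-1,1)$, define
\begin{equation}\label{eq:R}
\begin{aligned}
(\cR^1,\cR^2)&=\partial_tv+s\Sigma v-\Delta_*v+\Pi\cN v+\delta^2Dq,\\
\cR^3&=\partial_tW-\Delta_*W+\Pi\cN W+\partial_*q .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:residual}
The field $u=V+w$ is solenoidal, and
\[
\partial_tu+u\cdot\nabla u-\nu\Delta u+\delta^2\nabla q^\sharp=f_V+\sum_{i=1}^2\big(\langle\cN v^i\rangle+\cR^i\big)^\sharp e_i+\delta\big(\langle\cN W\rangle+\cR^3\big)^\sharp\hat e_3 ,
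\]
where $f_V=\partial_tV+V\cdot\nabla V-\nu\Delta V$.
\end{lemma}

\begin{proof}
By \eqref{eq:chainrule}, $\nabla\cdot w=(D\cdot v+\partial_*W)^\sharp=0$ and $w\cdot\nabla g^\sharp=(\cN g)^\sharp$. On the support of $w$ we have $w\cdot\nabla V=\sum_i(v^i)^\sharp Ae_i$. By \eqref{eq:frame}, this term and the time derivative of the frame add up to $s\Sigma v$. The other terms follow from \eqref{eq:chainrule}.
\end{proof}

The leading wave is
\[
b=\eta(t)a(X),\qquad b'=D_1b,\qquad\psi_0=(b\sin\zeta,0),\qquad v_0=(b\cos\zeta,0),\qquad W_0=-b'\sin\zeta .
\]
Its self-interaction is independent of $\zeta$:
\begin{equation}\label{eq:self}
(v_0\cdot D+W_0\partial_\zeta)v_0=(bb'\cos^2\zeta+bb'\sin^2\zeta,\,0)=(bb',0).
\end{equation}
Since $\partial_tb=(s-1)b$, it follows that $\cR^1=\cR^2=0$ for $\psi=\psi_0$ and $\delta=0$. The linearisation of $(\cR^1,\cR^2)$ at this point, in the variable $v=\partial_\zeta\psi$, is
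\[
\cL v=\partial_tv+s\Sigma v-\partial_\zeta^2v+\Pi\Big[(v_0\cdot D+W_0\partial_\zeta)v+\big(v\cdot D-(\partial_\zeta^{-1}D\cdot v)\,\partial_\zeta\big)v_0\Big].
\]

\subsection{The linearised problem}
Put $Z=bD_1$. In Fourier series in $\zeta$, the operator $\cL$ reduces to systems of the form
\begin{equation}\label{eq:chain}
\partial_tg_n+d_ng_n+c_n\big(Z+(n+1)b'\big)g_{n+1}+c_{n-1}\big(Z-(n-1)b'\big)g_{n-1}=F_n,\qquad g_n(0)=0,
\end{equation}
for real functions $g_n(t,X)$, $n\ge n_0\ge1$. We write $[g]_{\ell,m}=\sup_{t,n}n^\ell\|g_n(t)\|_{H^m(\RR^3)}$.

\begin{lemma}\label{lem:chain}
Fix numbers $0=c_{n_0-1}<c_{n_0}\le c_{n_0+1}\le\dots\le\frac12$, and let $d_n(t)$ be smooth with $n^2/2\le d_n\le3n^2$. Suppose that the $F_n$ are smooth and vanish for $|X|\ge r$, and that all $[F]_{\ell,m}$ are finite. Then \eqref{eq:chain} has a smooth solution on $[0,T]$ that vanishes for $|X|\ge r$, and
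\[
[g]_{\ell,m}\le C_{\ell,m}\sqrt T\,[F]_{\ell+1,m+\ell}\qquad\text{for all integers }\ell,m\ge0 .
\]
\end{lemma}

A direct energy estimate would give a constant exponential in $T$, with a rate that increases with $m$. This would not suffice for an expansion to all orders. Step 2 below removes the exponential.

\begin{proof}
\emph{Step 1: energy inequality and existence.}
The $L^2$ adjoint of $Z$ is $-Z-b'$. Hence the adjoint of $Z+(n+1)b'$ is $-(Z-nb')$, and the coupling in \eqref{eq:chain} is skew-symmetric. Let
\[
\cE_m=\sum_n\sum_{|\gamma|=m}\|\partial^\gamma g_n\|^2,\qquad
\cD_m=\sum_n\sum_{|\gamma|=m}n^2\|\partial^\gamma g_n\|^2,\qquad
\cG_m=\sum_n\sum_{|\sigma|=m-1}\big\||\nabla b|\,D_1\partial^\sigma g_n\big\|^2,
\]
with derivatives taken in $X$ and with $\cG_0=0$. Apply $\partial^\gamma$, $|\gamma|=m$, to \eqref{eq:chain}. The only commutator terms with $m$ derivatives on $g$ have the form $(\partial_ib)D_1\partial^\sigma g_{n\pm1}$ with $|\sigma|=m-1$. The others have fewer derivatives and coefficients of size $O(n)$. Using $\cE_m\le\cD_m$ and Young's inequality, we get
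\begin{equation}\label{eq:energy}
\dot\cE_m+\tfrac12\cD_m\le C\Big(\sum_n\|F_n\|_{H^m}^2+\sum_{j<m}\cD_j+\cG_m\Big).
\end{equation}
Duhamel's formula for $\partial_t+d_n$ gains a factor $n^{-2}$, while the coupling costs a factor $n$ and one derivative. Therefore
\begin{equation}\label{eq:duhamel}
[g]_{\ell+1,m}\le C\big([F]_{\ell,m}+[g]_{\ell,m+1}\big).
\end{equation}

The truncation of \eqref{eq:chain} to $n\le N$ is a symmetric hyperbolic system with smooth coefficients. For $|X|>r$ it is a homogeneous ODE, so its solution vanishes there. This solution satisfies \eqref{eq:energy} and \eqref{eq:duhamel}. Since $\cG_m\le C\cE_m$, Gr\"onwall's inequality bounds each $[g]_{\ell,m}$ by a constant depending on $T$ but not on $N$. Letting $N\to\infty$ gives a smooth solution for which all $[g]_{\ell,m}$ are finite.

It remains to prove
\begin{equation}\label{eq:goal}
M:=\sup_{[0,T]}\cE_m+\int_0^T\cD_m\dd t\le C\Lambda,\qquad\Lambda:=\int_0^T\sum_n\|F_n\|_{H^m}^2\dd t .
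\end{equation}
Indeed, \eqref{eq:goal} for all $m$ gives $[g]_{0,m}\le C\sqrt T[F]_{1,m}$, and iterating \eqref{eq:duhamel} yields the lemma. For $m=0$, \eqref{eq:goal} follows from \eqref{eq:energy}. Let $m\ge1$, and assume \eqref{eq:goal} at all lower orders.

\emph{Step 2: each harmonic is negligible.}
Call a quantity \emph{negligible} if for every $\theta>0$ it is at most $\theta M+C_\theta\Lambda$, with $C_\theta$ independent of $T$ and $F$. In this step and the next, $|\cdot|_2$ and $(\cdot,\cdot)_2$ are the norm and scalar product of $L^2([0,T]\times\RR^3)$. Fix $\sigma$ with $|\sigma|=m-1$, and put $h_n=\partial^\sigma g_n$, $y_n=Zh_n$ and $y_{n_0-1}=0$. We claim that $|y_n|_2^2$ is negligible for each fixed $n$.

By the definition of $M$,
\begin{equation}\label{eq:tail}
\sum_nn^2|y_n|_2^2\le CM .
\end{equation}
By the induction hypothesis, $\sup_t\|h_n\|^2+|h_n|_2^2\le C\Lambda$ and
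\begin{equation}\label{eq:h}
\partial_th_n=-c_ny_{n+1}-c_{n-1}y_{n-1}+\rho_n,\qquad|\rho_n|_2^2\le C_n\Lambda ,
\end{equation}
because $\rho_n$ contains only $\partial^\sigma F_n$ and derivatives of $g_{n-1},g_n,g_{n+1}$ of order at most $m-1$.

Differentiate $\int h_n\,Zh_{n+1}\dd X$ in time, integrate over $[0,T]$, and use the formula for the adjoint of $Z$:
\[
(\partial_th_n,y_{n+1})_2-(y_n,\partial_th_{n+1})_2=\int h_nZh_{n+1}\dd X\Big|_{t=T}+(b'h_n,\partial_th_{n+1})_2-(h_n,\dot Zh_{n+1})_2 .
\]
Here $\dot Z$ is the first order operator obtained by differentiating the coefficients of $Z$ in time; its coefficients are bounded. Each term on the right is $O_n(\Lambda+\sqrt{\Lambda M})$. Insert \eqref{eq:h} on the left and multiply by $c_n$. In terms of
\[
E_n=c_n^2|y_n|_2^2-c_{n-1}c_n(y_{n-1},y_{n+1})_2 ,
\]
the result is
\[
E_n-E_{n+1}+(c_{n+1}^2-c_n^2)|y_{n+1}|_2^2=O_n(\Lambda+\sqrt{\Lambda M}).
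\]
The $c_n$ are nondecreasing, and $|E_N|\le CM/N^2$ by \eqref{eq:tail}. Summing from $n$ to $N-1$ gives
\[
E_n\le CM/N^2+C_N(\Lambda+\sqrt{\Lambda M})\qquad\text{for all }N>n,
\]
with $C$ independent of $N$. Thus $E_n$ is negligible. Finally,
\[
c_n^2|y_n|_2^2\le E_n+C|y_{n-1}|_2\sqrt M ,
\]
and the last term is negligible whenever $|y_{n-1}|_2^2$ is. The claim follows by induction on $n$, starting from $y_{n_0-1}=0$.

\emph{Step 3: conclusion.}
Since $a=a_0^2$ and $\eta\le1$, we have $|\nabla b|^2\le Cb\le\theta+C\theta^{-1}b^2$ for every $\theta>0$. Integrating \eqref{eq:energy} and using \eqref{eq:tail}, we obtain for every $N$
\[
M\le C\Lambda+C\theta M+C\theta^{-1}\Big(\frac M{N^2}+\sum_{|\sigma|=m-1}\sum_{n\le N}|Z\partial^\sigma g_n|_2^2\Big).
\]
Choose $\theta$ small and then $N$ large. The remaining finite sum is negligible by Step 2. This gives $M\le\frac34M+C\Lambda$, which proves \eqref{eq:goal} because $M$ is finite.
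\end{proof}

Let $\cX$ be the space of families of profiles $g$, indexed by $T\ge10$, such that $\langle g\rangle=0$ and, for every multi-index $\gamma$ in $(t,X,\zeta)$,
\[
|\partial^\gamma g|\le C_\gamma T^{C_\gamma}\eta(t).
\]
Equivalently, all derivatives of $g/\eta$ are bounded by powers of $T$. This space is preserved by differentiation, by $D_i$ and $\partial_\zeta^{-1}$, by multiplication by $s$, and by $(g,\tilde g)\mapsto\Pi(g\tilde g)$.

\begin{lemma}\label{lem:linear}
For every $F\in\cX^2$ there is $v\in\cX^2$ with $\cL v=F$.
\end{lemma}

\begin{proof}
Write $v=(\alpha,\beta)$ and expand in the functions $e^{in\zeta}$. The zero modes vanish and the profiles are real, so only $n\ge1$ matters. The equations below have real coefficients, and we solve for real and imaginary parts separately.

The second component of $\cL v=F$ involves only $\beta$:
\[
\partial_t\beta_n+(s+n^2)\beta_n+\tfrac12\big(Z+(n+1)b'\big)\beta_{n+1}+\tfrac12\big(Z-(n-1)b'\big)\beta_{n-1}=F^2_n,\qquad\beta_0=0 .
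\]
For $g_n=\beta_n/\eta$ this is \eqref{eq:chain} with $n_0=1$, $c_n=\frac12$ and $d_n=n^2+2s-1$. Lemma \ref{lem:chain} bounds all derivatives of $\beta/\eta$ in $(X,\zeta)$ by powers of $T$. Differentiating the equation does the same for time derivatives. Hence $\beta\in\cX$.

In the first component we move the terms containing $\beta$ to the right, which becomes
\[
G=F^1-\Pi\big[\beta\,D_2b\cos\zeta+b\sin\zeta\,\partial_\zeta^{-1}D_2\beta\big]\in\cX .
\]
The coupling terms that remain on the left are
\[
\Pi\big[\cos\zeta\,Z\alpha-b'\sin\zeta\,\partial_\zeta\alpha+b'\cos\zeta\,\alpha+\sin\zeta\,\partial_\zeta^{-1}Z\alpha\big].
\]
Taking Fourier coefficients, we find
\begin{equation}\label{eq:alpha}
\partial_t\alpha_n+(n^2-s)\alpha_n+\frac{n+2}{2(n+1)}\big(Z+(n+1)b'\big)\alpha_{n+1}+\frac{n-2}{2(n-1)}\big(Z-(n-1)b'\big)\alpha_{n-1}=G_n ,
\end{equation}
where the last term on the left is absent for $n=1$. That term also vanishes for $n=2$, so the equations for $n\ge2$ form a closed system. For $g_n=\sqrt{n^2-1}\,\alpha_n/\eta$ this system is \eqref{eq:chain}, with right-hand side $\sqrt{n^2-1}\,G_n/\eta$ and
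\[
n_0=2,\qquad d_n=n^2-1,\qquad c_n=\frac12\sqrt{1-\frac2{n(n+1)}} .
\]
The $c_n$ increase and $c_1=0$, so Lemma \ref{lem:chain} applies. Finally, \eqref{eq:alpha} with $n=1$ reads
\[
\partial_t(\alpha_1/\eta)=G_1/\eta-\tfrac34(Z+2b')(\alpha_2/\eta).
\]
Integrating from $t=0$ costs one more factor $T$. As before, the equations control the time derivatives, and $\alpha\in\cX$.
\end{proof}

\section{Main proposition}\label{sec:main}

We now construct the cycles. What matters for the schedule is that the bounds on the force do not depend on the viscosity.

\begin{proposition}\label{prop:cycle}
There exist $\nu_0>0$, $\Gamma_0>1$ and constants $C_k$ such that the following holds. For every $\nu\in(0,\nu_0]$ there are a time $T_\nu\ge1$ and a smooth solution $(\bar u_\nu,\bar p_\nu)$ of \eqref{NS} with a force $\bar f_\nu$, all compactly supported in $(0,T_\nu)\times B_{4r}$, such that $\bar u_\nu$ is $\Gamma_0$-anomalous on $[0,T_\nu]$ and
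\[
\|\bar f_\nu\|_{C^k_{t,x}}\le C_k\qquad\text{for all }k\ge0 .
\]
Both $\bar u_\nu$ and $\bar f_\nu$ have zero spatial mean.
\end{proposition}

\begin{lemma}\label{lem:expansion}
There are $\psi_j\in\cX^2$ and $q_j\in\cX$, $j\ge0$, independent of $\delta$ and with $\psi_0$ as in Section \ref{sec:waves}, such that for every $N$ the choice
\[
\psi=\sum_{j=0}^N\delta^j\psi_j,\qquad q=\sum_{j=0}^N\delta^jq_j
\]
makes each $\cR^i$ a polynomial in $\delta$ with coefficients in $\cX$, divisible by $\delta^{N+1}$.
\end{lemma}

\begin{proof}
The expressions \eqref{eq:R} are polynomial in $\delta$. They contain only linear terms in the profiles and quadratic terms to which $\Pi$ is applied. So their coefficients lie in $\cX$ whenever the $\psi_j$ and $q_j$ do.

The coefficient of $\delta^0$ in $(\cR^1,\cR^2)$ vanishes by \eqref{eq:self}. For $1\le j\le N$ the coefficient of $\delta^j$ is $\cL(\partial_\zeta\psi_j)-F_j$, where $F_j$ depends only on the $\psi_i$ and $q_i$ with $i<j$. For $0\le j\le N$ the coefficient of $\delta^j$ in $\cR^3$ is $\partial_\zeta q_j-G_j$, where $G_j$ depends only on $\psi_0,\dots,\psi_j$ and $q_{j-1}$. We therefore determine $q_0,\psi_1,q_1,\psi_2,\dots$ in this order, using $\partial_\zeta^{-1}$ and Lemma \ref{lem:linear}.
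\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cycle}]
Let $\nu\le e^{-4}$ and $T=T_\nu=(\log\nu)^2$. Fix $N\ge1$ for the moment, and let $w$ be given by \eqref{eq:w} and Lemma \ref{lem:expansion}. Choose $\chi\in C_c^\infty((0,T);[0,1])$ equal to $1$ on $[1,T-1]$, with derivatives bounded independently of $T$. Set
\[
\bar u=\chi(V+w),\qquad\bar p=\chi\delta^2q^\sharp,\qquad\bar f=\partial_t\bar u+\bar u\cdot\nabla\bar u-\nu\Delta\bar u+\nabla\bar p .
\]
The field $\bar u$ is solenoidal and compactly supported in a ball. Hence it has zero mean, and so does $\bar f$.

For any profile we have $\|g^\sharp\|_{C^k}\le C_k\delta^{-k}\|g\|_{C^k}$, and the factor $\delta^{-k}$ can be dropped if $g$ does not depend on $\zeta$. On $[1,T-1]$ we use Lemma \ref{lem:residual}. The term $f_V$ is bounded in every $C^k$. The mean terms do not depend on $\zeta$, and by \eqref{eq:self} they equal $(bb')^\sharp e_1$ up to $\delta$ times a polynomially bounded error. The terms $\cR^i$ carry a factor $\delta^{N+1}$. On $[0,1]\cup[T-1,T]$ we have $\eta\le e^{-T/20}$. There $\bar f$ is the residual of $\chi V$, plus terms containing $w$ or $q^\sharp$ with at most two derivatives. Altogether, for all $k$,
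\begin{equation}\label{eq:fbound}
\|\bar f\|_{C^k}\le C_k'+C_{k,N}T^{C_{k,N}}\big(\delta+\delta^{N+1-k}+\delta^{-k-2}e^{-T/20}\big),
\end{equation}
with $C'_k$ independent of $N$. For $k\le N$ the second term tends to $0$ as $\nu\to0$.

In the same way, uniformly in $(t,x)$,
\[
w=(b\cos\zeta)^\sharp e_1+O_N(\delta T^{C_N}),\qquad\delta\nabla w=-(b\sin\zeta)^\sharp\,e_1\otimes\hat e_3+O_N(\delta T^{C_N}).
\]
On $[T/3,2T/3]$ we have $b=a$. Since $\det\Phi=1$, it follows that on this interval
\[
\nu\|\nabla\bar u(t)\|^2=\int a(X)^2\sin^2(X_3/\delta)\dd X+o(1)=\tfrac12\|a\|^2+o(1)\qquad\text{as }\nu\to0 .
\]
We can thus choose $e^{-4}\ge\kappa_1>\kappa_2>\dots\to0$ such that, for $\nu\le\kappa_N$,
\begin{equation}\label{eq:three}
\|\bar f\|_{C^k}\le C_k'+1\quad(k\le N),\qquad|\bar u|+\delta|\nabla\bar u|\le C,\qquad\epsilon_{[0,T]}\ge\tfrac1{12}\|a\|^2 ,
\end{equation}
with $C$ independent of $N$.

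Put $\nu_0=\kappa_1$, and for $\nu\in(\kappa_{N+1},\kappa_N]$ use the expansion of order $N$. Fix $k\ge1$. If $\nu\le\kappa_k$, then \eqref{eq:three} bounds $\|\bar f\|_{C^k}$. If $\nu>\kappa_k$, then $N<k$ and $\nu$ lies in a compact subinterval of $(0,\infty)$, so \eqref{eq:fbound} gives a bound depending only on $k$. The upper bounds in \eqref{eq:Z} and the lower bound on $\epsilon_{[0,T]}$ follow from \eqref{eq:three}. The energy identity gives
\[
\epsilon_{[0,T]}=\frac1T\int_0^T(\bar f,\bar u)\dd t\le C\,U_{[0,T]},
\]
which provides the lower bound on $U_{[0,T]}$.
\end{proof}

\section{Construction of the force}\label{sec:force}

\subsection{Parameters}\label{sec:param}
For $\bar\nu\in(0,\nu_0]$ and $L\in\NN$, let $\bar u_{\bar\nu}^L$ and $\bar f_{\bar\nu}^L$ consist of $L$ consecutive copies of the cycle of Proposition \ref{prop:cycle}, placed on $[0,LT_{\bar\nu}]$ and extended by zero. Then $\bar u_{\bar\nu}^L$ is a smooth solution and is $\Gamma_0$-anomalous on $[0,LT_{\bar\nu}]$. Let $\omega(\bar\nu,L)$ be the tolerance given by Lemma \ref{lem:stab} for this solution, with $t_0=-1$, $t_*=0$ and $t_1=LT_{\bar\nu}$.

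For each $n\in\NN$, compactness gives a finite set $\mathcal V_n\subset[\nu_0/n,\nu_0]$ such that
\begin{equation}\label{eq:cover}
[\nu_0/n,\nu_0]\subset\bigcup_{\bar\nu\in\mathcal V_n}\big(\bar\nu-\omega(\bar\nu,n),\,\bar\nu+\omega(\bar\nu,n)\big).
\end{equation}
We assign the pairs $(n,\bar\nu)$ with $\bar\nu\in\mathcal V_n$ bijectively to the odd integers $k\ge1$.

Let $\cP=(0,\nu_0]\times H$, a Polish space whose points we denote by $\xi=(\nu,\uin)$. Let $\mathcal C\subset\cP$ be the countable set prescribed in Theorem \ref{thm:main}(ii). To each even $k$ we assign a target $O_k$. It is either a nonempty member of a fixed countable base of $\cP$ or a singleton in $\mathcal C$, and each such set is used infinitely often.

\subsection{Definition of the force}\label{sec:def}
We construct times $0=t_1<t_2<\cdots$, the force, and a family of solutions by induction. At the start of stage $k$ the force is defined on $[0,t_k]$ and vanishes near $t_k$. For each $\xi\in\cP$ we have a Leray--Hopf solution $u^\xi$ on $[0,t_k]$ with viscosity and datum $\xi$, and the map $\xi\mapsto u^\xi(t_k)$ is Borel.

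\medskip
\noindent\emph{Odd stages.} Let $(n,\bar\nu)$ be the pair assigned to $k$. Choose $Q\ge1$ so large that
\begin{equation}\label{eq:Q}
\frac{n}{\mu\nu_0Q}\Big(n+\int_0^{t_k}\|f\|\dd t\Big)^2<\omega(\bar\nu,n)^2 .
\end{equation}
Put $S_k=t_k+Q+1$ and $t_{k+1}=S_k+nT_{\bar\nu}$, and define
\[
f(t)=\begin{cases}0&t\in[t_k,S_k],\\ \bar f^{\,n}_{\bar\nu}(t-S_k)&t\in[S_k,t_{k+1}].\end{cases}
\]
Continue the solutions $u^\xi$ to $t_{k+1}$ by Lemma \ref{lem:borel}.

\medskip
\noindent\emph{Even stages.} By Lemma \ref{lem:borel}, continue each $u^\xi$ with zero force to a solution $\tilde u^\xi$ on $[t_k,\infty)$. The maps $\xi\mapsto\tilde u^\xi(t_k+m)\in H$, $m\in\NN$, are Borel. A Borel map between Polish spaces is continuous when restricted to a suitable dense $G_\delta$ set \cite[Theorem 8.38]{Kechris}. So there is a dense $G_\delta$ set $\cP_k\subset\cP$ on which all these restrictions are continuous. If $O_k$ is open, choose $\xi_k=(\nu_k,u_{{\rm in},k})\in O_k\cap\cP_k$. If $O_k$ is a singleton, let $\xi_k$ be its point.

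Write $\tilde u=\tilde u^{\xi_k}$. By Theorem \ref{thm:eventual} there is $m\in\NN$ such that, with $S_k=t_k+m+1$, the field $\tilde u$ is smooth on $[S_k-1,S_k]\times\overline\Omega$ and has $C^{k+1}$ norm at most $1$ there. Let $\vartheta(t)=\vartheta_0(t-S_k)$, where $\vartheta_0$ is a fixed smooth function on $[-1,0]$ that equals $1$ near $-1$ and $0$ near $0$. Define
\[
f(t)=\begin{cases}0&t\in[t_k,S_k-1],\\
\dot\vartheta\,\tilde u+(\vartheta^2-\vartheta)\,\tilde u\cdot\nabla\tilde u&t\in[S_k-1,S_k],\\
\bar f^{\,L}_{\nu_k}(t-S_k)&t\in[S_k,t_{k+1}],\end{cases}
\]
where $t_{k+1}=S_k+LT_{\nu_k}$ and $L$ is so large that
\begin{equation}\label{eq:L}
LT_{\nu_k}\ge(1+S_k)R_k^2,\qquad R_k=\|u_{{\rm in},k}\|+1+\int_0^{S_k}\|f\|\dd t .
\end{equation}
Set $u^\xi=\tilde u^\xi$ on $[t_k,S_k-1]$. Then continue $u^\xi$ from time $S_k-1$ to $t_{k+1}$ with the force $f$, by Lemma \ref{lem:borel}.

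\medskip
Since $t_{k+1}\ge t_k+1$, this defines $f$, and Leray--Hopf solutions $u^\xi$, on $[0,\infty)$.

\begin{lemma}
The force $f$ belongs to $C_b^\infty([0,\infty)\times\overline\Omega)$. On the torus it has zero mean.
\end{lemma}

\begin{proof}
Each piece is smooth and vanishes near the ends of its time interval, and on the torus each piece has zero mean. Fix $j$. The cycles are bounded in $C^j$ by Proposition \ref{prop:cycle}. The middle pieces of the even stages $k\ge j$ are bounded in $C^j$ by a constant depending only on $j$. Only finitely many pieces remain.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We take $\Gamma=4\Gamma_0$ and the force of Section \ref{sec:force}.

\medskip
\noindent\emph{Part (i).} Let $\nu\in(0,\nu_0]$ and $n\ge\nu_0/\nu$. By \eqref{eq:cover} there is $\bar\nu\in\mathcal V_n$ with $|\nu-\bar\nu|<\omega(\bar\nu,n)$. Let $k$ be the odd stage assigned to $(n,\bar\nu)$, and put $I_n=[S_k,t_{k+1}]$. This interval depends only on $\nu$ and $n$, and $|I_n|=nT_{\bar\nu}\ge n$.

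Let $u$ be any Leray--Hopf solution with viscosity $\nu$ and $\|\uin\|\le n$. Lemma \ref{lem:energy} and \eqref{eq:Q} give
\[
\|u(t)\|<\omega(\bar\nu,n)\qquad\text{for all }t\in[S_k-1,S_k].
\]
Almost every such $t$ is admissible, and the reference solution $\bar u_{\bar\nu}^n(t-S_k)$ vanishes at these times. By Lemma \ref{lem:stab}, $u$ is $2\Gamma_0$-anomalous on $I_n$.

\medskip
\noindent\emph{Part (ii).} Fix an even $k$. On $[S_k-1,t_{k+1}]$, let $\bar u$ equal $\vartheta\tilde u$ up to time $S_k$ and $\bar u^L_{\nu_k}(\cdot-S_k)$ afterwards. It is a smooth solution with viscosity $\nu_k$ and force $f$. It is $\Gamma_0$-anomalous on $[S_k,t_{k+1}]$, and $\bar u(S_k-1)=u^{\xi_k}(S_k-1)$. Let $\omega_k$ be the tolerance that Lemma \ref{lem:stab} gives for $\bar u$. We call $\xi=(\nu,\uin)$ \emph{$k$-good} if
\[
|\nu-\nu_k|<\omega_k,\qquad\|\uin-u_{{\rm in},k}\|<1,\qquad\|u^\xi(S_k-1)-u^{\xi_k}(S_k-1)\|<\omega_k .
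\]

We claim that if $\xi$ is $k$-good, then $u^\xi$ is $\Gamma$-anomalous on $[0,t_{k+1}]$. The junction time $S_k-1$ is admissible for $u^\xi$, so Lemma \ref{lem:stab} shows that $u^\xi$ is $2\Gamma_0$-anomalous on $[S_k,t_{k+1}]$. By \eqref{eq:L}, this interval makes up at least half of $[0,t_{k+1}]$, which gives the lower bounds $(4\Gamma_0)^{-1}$. By Lemma \ref{lem:energy} and \eqref{eq:L},
\[
\int_0^{S_k}\big(\|u^\xi\|^2+\nu\|\nabla u^\xi\|^2\big)\dd t\le(1+S_k)R_k^2\le t_{k+1}.
\]
Both averages over $[0,t_{k+1}]$ are therefore at most $2\Gamma_0+1\le\Gamma$. This proves the claim.

The point $\xi_k$ is $k$-good. Hence every point of $\mathcal C$ is $k$-good for infinitely many $k$. If $O_k$ is open, then continuity on $\cP_k$ gives an open set $O_k'$, with $\xi_k\in O_k'\subset O_k$, such that all points of $O'_k\cap\cP_k$ are $k$-good. For the other values of $k$ put $O_k'=\emptyset$. Every basic open set is used infinitely often, so $\bigcup_{k\ge j}O_k'$ is open and dense for every $j$. The set
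\[
\mathcal C\ \cup\ \Big(\bigcap_{k\text{ even}}\cP_k\ \cap\ \bigcap_{j\ge1}\bigcup_{k\ge j}O_k'\Big)
\]
is thus residual, and each of its points is $k$-good for infinitely many $k$. Since $t_{k+1}\to\infty$, the claim completes the proof. \qed

\begin{remark}
Part (i) does not use the even stages. If they are omitted, the force is supported in $B_{4r}$, which can be any prescribed small ball in $\Omega$.
\end{remark}

\appendix
\section{Proofs on Leray--Hopf solutions}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:energy}]
Let $y(t)=\|\uin\|^2+2\int_0^t\|f\|\,\|u\|$. By \eqref{eq:EI},
\[
\|u(t)\|^2+2\nu\int_0^t\|\nabla u\|^2\le y(t).
\]
Hence $\dot y\le2\|f\|\sqrt y$, and $y\le R^2$ on $[0,t_1]$. If $f=0$ on $[t_1,t_1+Q+1]$, then $y$ is constant there, so
\[
2\mu\nu\int_{t_1}^{t_1+Q}\|u\|^2\le R^2 .
\]
Consequently $\|u(t')\|^2\le R^2/(\mu\nu Q)$ on a subset of $[t_1,t_1+Q]$ of positive measure. This subset contains an admissible time, and \eqref{eq:EI} propagates the bound from that time up to $t_1+Q+1$.
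\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stab}]
Let $d=u-\bar u$. Add \eqref{eq:EI} to the energy identity for $\bar u$, and subtract twice the identity for $(u,\bar u)$ obtained by testing the equation for $u$ with $\bar u$. For $t\in[t',t_1]$ this gives
\[
\|d(t)\|^2+2\nu\int_{t'}^t\|\nabla d\|^2\le\|d(t')\|^2-2\int_{t'}^t(d\cdot\nabla\bar u,d)+2(\bar\nu-\nu)\int_{t'}^t(\nabla\bar u,\nabla d).
\]
If $\omega<\bar\nu/2$, the inequalities of Young and Gr\"onwall yield
\[
\sup_{[t',t_1]}\|d\|^2+\nu\int_{t'}^{t_1}\|\nabla d\|^2\le C\omega^2,
\]
where $C$ depends only on $\bar u$, $\bar\nu$ and $t_1-t_0$. So $U_I^2$ and $\epsilon_I$ for $u$ differ by $O(\omega)$ from the corresponding quantities for $\bar u$. It suffices to take $\omega$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:borel}]
Let $\mathcal S(\nu,w)$ be the nonempty set of Leray--Hopf solutions with $u(t_0)=w$. We view it in the Polish space $Y=C_{\rm loc}([t_0,\infty);(H^1_\sigma)')$. Suppose that $(\nu_j,w_j)\to(\nu,w)$ and $u_j\in\mathcal S(\nu_j,w_j)$. Locally in time, $u_j$ is bounded in $L^\infty H\cap L^2H^1_\sigma$ and $\partial_tu_j$ is bounded in $L^{4/3}(H^1_\sigma)'$. A subsequence therefore converges to a weak solution $u$ in $Y$, weakly in $L^2_{\rm loc}H^1_\sigma$, strongly in $L^2_{\rm loc}H$, and strongly in $H$ at almost every time. Lower semicontinuity gives \eqref{eq:EI} for $t'=t_0$ and for almost every $t'$. Thus $u\in\mathcal S(\nu,w)$.

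It follows that $\mathcal S$ has compact values, and that $\{(\nu,w):\mathcal S(\nu,w)\cap F\ne\emptyset\}$ is closed for every closed $F\subset Y$. Open subsets of $Y$ are countable unions of closed sets, so the Kuratowski--Ryll-Nardzewski theorem \cite[Theorem 12.13]{Kechris} provides a Borel selection. Evaluation at time $t$ is continuous from $Y$ to $(H^1_\sigma)'$. Closed balls of $H$ are closed in $(H^1_\sigma)'$ and generate the Borel sets of $H$. Hence $(\nu,w)\mapsto u(t)$ is Borel as a map into $H$.
\end{proof}

\end{document}
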